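# Counting Hamilton cycles in dense regular graphs with a Gaussian expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $c>0$, we give a deterministic fully polynomial-time approximation scheme for the number of Hamilton cycles in regular graphs and digraphs with $n$ vertices and degree at least $cn$. No connectivity or expansion is assumed. The scheme also applies to all digraphs with minimum semidegree at least $(1/2+\gamma)n$. It combines a truncated Gaussian expansion, which has small additive error, with a gap theorem: if such a digraph has one Hamilton cycle, then an inverse polynomial fraction of its cycle factors are Hamilton cycles.

## 1. Introduction

Deciding whether a graph has a Hamilton cycle is NP-complete, so efficient approximate counting can be expected only in restricted classes. Dyer, Frieze and Jerrum (1998) gave a randomized approximation scheme for undirected graphs with minimum degree at least $(1/2+\gamma)n$, where exact counting is still #P-complete. Randomized schemes are also known for random digraphs (Frieze and Suen 1992) and for digraphs with minimum semidegree at least $(3/4+\gamma)n$ (Zhang and Bai 2011).

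At minimum degree $(1/2-\gamma)n$ the decision problem is again NP-complete (Dahlhaus, Hajnal and Karpinski 1993). Regular graphs behave better. Kühn, Lo, Osthus and Staden (2015) decomposed dense regular graphs into robustly expanding parts. Using this, Patel and Stroh (2022) gave a polynomial-time algorithm that determines Hamiltonicity up to a bounded number of omitted vertices.

We solve the approximate counting problem for this class, deterministically and for digraphs as well as graphs. The difficulty is that the graph may be nearly disconnected or nearly bipartite, so that a few edges decide whether the count is zero. To our knowledge, no polynomial-time scheme, even a randomized one, has been published for this class.

Our algorithm draws on the low-rank and Taylor truncation methods of Barvinok (1996, 2016), and on the determinantal approximation to the permanent of McCullagh (2014). The closest algorithmic work is that of Yi (2026), who uses a Gaussian truncation to approximate permanents and hafnians above the degree threshold $n/2$. The comparison of Hamilton cycles with cycle factors by switchings follows Dyer, Frieze and Jerrum (1998). Balancing and connecting dense parts by a system of paths is an idea from Kühn et al. (2015) and Gruslys and Letzter (2021).

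## 2. Hamilton Cycles and Cycle Factors

### 2.1 Sums of cyclic products

For an $n\times n$ matrix $P$ and a permutation $\sigma$ of $[n]$, let $w(\sigma)=\prod_vP_{v,\sigma(v)}$, and put
$$\operatorname{per}P=\sum_\sigma w(\sigma),\qquad \operatorname{cyp}P=\sum_{\sigma\text{ has one cycle}}w(\sigma).$$
For the adjacency matrix of a digraph, these sums count the cycle factors and the Hamilton cycles.

Write $P_S$ for a principal submatrix. Expansion by the cycle through a distinguished index (Yang, Miescke and McCullagh 2012, Section 3.1) gives, for $1\in V$,
$$\operatorname{per}P_V=\sum_{1\in U\subseteq V}\operatorname{cyp}(P_U)\operatorname{per}(P_{V\setminus U}).$$
For any nonempty $V$ we also have $\sum_{S\subseteq V}\det(-P_S)\operatorname{per}(P_{V\setminus S})=0$, since each cycle receives weight $1-1$. Together these give the identity of Goulden and Jackson (1981),
$$\operatorname{cyp}P=\sum_{S\subseteq[n]\setminus\{1\}}\det(-P_S)\operatorname{per}(P_{[n]\setminus S}).\tag{1}$$

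Fix $K\ge1$. Let $\mathcal P_K$ be the class of doubly stochastic matrices of order $n\ge 2$ with zero diagonal whose nonzero entries lie in $[1/(Kn),K/n]$. Throughout, $C$ denotes a constant that may change from line to line. Constants depend only on $K$ unless indicated, and $n$ is assumed large in the proofs. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$.

### 2.2 A gap theorem

**Theorem 2.1.** *If $P\in\mathcal P_K$, then either $\operatorname{cyp}P=0$ or*
$$\operatorname{cyp}P\ \ge\ n^{-C}\operatorname{per}P\ \ge\ n^{-C}e^{-n}.$$

The second inequality follows from the van der Waerden bound $\operatorname{per}P\ge n!/n^n$ (Egorychev 1981; Falikman 1981). The first is proved in the Appendix.

**Example 2.1.** Take $k\ge2$ complete digraphs, each on $d+1\ge3$ vertices. Delete an arc $a_ib_i$ from the $i$th, and add the arcs $a_ib_{i+1}$, with indices modulo $k$. The result is $d$-regular, with $\{(d-1)!\}^k$ Hamilton cycles and at least $\{(d+1)!/6\}^k$ cycle factors. The exponent in Theorem 2.1 must therefore grow with $K$.

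### 2.3 The approximation scheme

The following is proved in Section 3.

**Theorem 2.2.** *Let $P$ be a rational matrix with $\|P\|\le1$ and $|P_{uv}|\le K/n$. For $0<\varepsilon<1$, a number within $\varepsilon e^{-n}$ of $\operatorname{cyp}P$ can be computed deterministically in time polynomial in the input length and $1/\varepsilon$.*

For $P\in\mathcal P_K$, apply this with $\varepsilon n^{-C}/3$ in place of $\varepsilon$, where $C$ comes from Theorem 2.1. Return zero if the estimate is below $n^{-C}e^{-n}/2$. We obtain

**Theorem 2.3.** *For each fixed $K$, there is a deterministic algorithm that, given a rational $P\in\mathcal P_K$ and $0<\varepsilon<1$, returns a number within $\varepsilon\operatorname{cyp}P$ of $\operatorname{cyp}P$. Its running time is polynomial in the input length and $1/\varepsilon$.*

The degree of the polynomial depends on $K$, and the value given by our proof is very large.

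## 3. Gaussian Approximations for the Cyclic Sum

### 3.1 The expansion

For a polynomial $f$ in $w=(x,y)\in\mathbb C^{2n}$ and an $n\times n$ matrix $M$, define
$$\langle f\rangle_M=\exp\Big(\sum_{u,v}M_{uv}\partial_{x_u}\partial_{y_v}\Big)f\,\Big|_{w=0}.$$
Then $\langle\prod_{v\in V}x_vy_v\rangle_M=\operatorname{per}M_V$. By (1), $\operatorname{cyp}P=\langle\Phi\rangle_P$, where
$$\Phi(x,y)=\sum_{S\not\ni1}\det(-P_S)\prod_{v\notin S}x_vy_v=x_1y_1\det\{\operatorname{diag}(x_vy_v)-P\}_{[n]\setminus\{1\}}.\tag{2}$$
If $M=\sum_is_i\mathbf u_i\mathbf v_i^{T}$ and the $g_i$ are independent standard complex Gaussian variables, Wick's formula gives
$$\langle f\rangle_M=E\,f\Big(\sum_i s_i^{1/2}g_i\mathbf u_i,\ \sum_i s_i^{1/2}\bar g_i\mathbf v_i\Big).\tag{3}$$

Let $P=\sum_is_i\mathbf u_i\mathbf v_i^T$ be a real singular value decomposition, and set $\eta=1/300$. Choose $r$ so that $s_i\ge\eta/2$ for $i\le r$ and $s_i\le\eta$ for $i>r$. Since $\|P\|_F\le K$, we have $r=O(1)$. Put $B=\sum_{i>r}s_i\mathbf u_i\mathbf v_i^T$. The rows and columns of $P$, and hence of $B$, have norm at most $K/\sqrt n$. By Cauchy–Schwarz, $|(P-B)_{uv}|\le 2K^2/(\eta n)$, so $B_{uv}=O(1/n)$.

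For $g\in\mathbb C^r$, let $\xi=\xi(g)\in\mathbb C^{2n}$ be the argument of $f$ in (3), with the sums restricted to $i\le r$. Then $\|\xi\|^2\le2\|g\|^2$, and
$$\operatorname{cyp}P=E\,G(g,1),\qquad G(g,z)=\langle\Phi(\xi+w)\rangle_{zB}.\tag{4}$$

Fix $g$. Classify the $2n$ coordinates as good or bad, in any way such that $|\xi_l|\ge1/3$ for good $l$ and $|\xi_l|\le1/2$ for bad $l$. Let $a_l=1/\xi_l$ for good $l$ and $a_l=0$ for bad $l$. Define
$$Q_l=a_lw_l-\tfrac12a_l^2w_l^2,\qquad Q=\sum_lQ_l,\qquad R(w)=\Phi(\xi+w)e^{-Q}.$$
Let $R_j$ be the homogeneous part of $R$ of degree $j$. Put $G_j(g,z)=\langle R_je^Q\rangle_{zB}$, regarded as a power series in $z$. The approximation of order $J$ to $G(g,1)$ is $\sum_{j\le J}G_j(g,1)$.

Each term has a closed form. With
$$\mathcal B=\begin{pmatrix}0&B\\B^T&0\end{pmatrix},\qquad \Delta=\operatorname{diag}(a_l^2),\qquad \Sigma=z(I+z\mathcal B\Delta)^{-1}\mathcal B,$$
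the matrix $\Sigma$ is symmetric, and the Gaussian integration formula reads
$$\langle e^{Q+t^Tw}\rangle_{zB}=\det(I+z\mathcal B\Delta)^{-1/2}\exp\{\tfrac12(a+t)^T\Sigma(a+t)\}.\tag{5}$$
Differentiation at $t=0$ evaluates the bracket of $e^Q$ times any monomial.

### 3.2 Accuracy of the approximations

**Lemma 3.1.** *There is a constant $C_1\ge1$ such that the following holds with $b_0=1$ and $b_j=(C_1j/n)^{j/6}$. For $j\le\eta^3n$, the series $G_j(g,z)$ converges on $|z|\le2$. On this disc,*
$$|G(g,z)|\le Ce^{\|g\|^2-n+4K\sqrt n},\qquad |G_j(g,z)|\le Ce^{\|g\|^2-n}b_j.$$

*Proof.* With $t=|x_vy_v|$, row $v$ of the matrix in (2) has squared norm at most
$$t^2+2tK/n+K^2/n\le e^{2t-2}(1+C/n).$$
Hadamard's inequality therefore gives $|\Phi(w)|\le C\exp(\|w\|^2/2-n)$. Apply (3) to $zB$. The resulting random vector is orthogonal to $\xi$, so
$$|G(g,z)|\le Ce^{\|g\|^2-n}\prod_{i>r}(1-2s_i)^{-1}.$$
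The first bound follows because $\sum_is_i\le K\sqrt n$.

For the second, let $T=\sum_l(|\xi_l|-1)^2$. There are at most $4T$ bad coordinates. Put $\hat\xi_l=|\xi_l|$ for good $l$ and $\hat\xi_l=1/2$ for bad $l$. In both cases,
$$\log\hat\xi_l\le\tfrac12(|\xi_l|^2-1)-\tfrac16(|\xi_l|-1)^2,\qquad |a_l-\bar\xi_l|\le4\big||\xi_l|-1\big|.$$
Hence
$$\Xi:=\prod_l\hat\xi_l\le e^{\|g\|^2-n-T/6},\qquad\|a-\bar\xi\|^2\le16T.\tag{6}$$

We next bound the moments. Since $\|z\mathcal B\Delta\|\le18\eta<1/2$, the right side of (5) is analytic on the disc, and $\|\Sigma\|\le4\eta$. The determinant factor is bounded, because $\mathcal B\Delta$ has trace zero and bounded Frobenius norm. The rows of $\Sigma$ have norm $O(n^{-1/2})$. The identity $\Sigma=z\mathcal B-z\mathcal B\Delta\Sigma$ then shows that its entries are $O(1/n)$.

The singular vectors are real, so $\mathcal B\bar\xi=0$ and $\Sigma\bar\xi=0$. By (6), $|a^T\Sigma a|/2\le32\eta T$, and the entries of $\Sigma a$ are $O(\sqrt{T/n})$.

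A derivative of order $j$ of (5) at $t=0$ equals $\langle e^Q\rangle_{zB}$ times a sum over partitions of $j$ indices into singletons and pairs. Singletons contribute entries of $\Sigma a$, and pairs contribute entries of $\Sigma$. Compare this sum with the $j$th moment of a real normal variable with mean $C\sqrt{T/n}$ and variance $C/n$. For every monomial $w^\alpha$ of degree $j$, we get
$$|\langle w^\alpha e^Q\rangle_{zB}|\le Ce^{32\eta T}\{C(T+j)/n\}^{j/2}.\tag{7}$$

It remains to bound the coefficients of $R$. For $0<\rho\le1$, use the submultiplicative norm $\|\sum_\alpha f_\alpha w^\alpha\|_\rho=\sum_\alpha|f_\alpha|\rho^{|\alpha|}$. Since $(1+t)e^{-t+t^2/2}=1+O(t^3)$, the factor $(\xi_l+w_l)e^{-Q_l}$ has norm at most $\hat\xi_l(1+C\rho^3)$ for good $l$. For bad $l$ its norm is at most $\hat\xi_le^{2\rho}$. In either case $\|e^{-Q_l}\|_\rho\le C\hat\xi_l$. Thus (2) gives
$$\|R\|_\rho\le\Xi\, e^{Cn\rho^3+8T\rho}\sum_SC^{|S|}|\det P_S|.$$
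By Hadamard's inequality, the last sum is at most $\sum_k(CK\sqrt k)^k/k!=O(1)$.

For $j\ge1$, take $\rho=(j/n)^{1/3}\le\eta$. The absolute values of the coefficients of $R_j$ sum to at most $\rho^{-j}\|R\|_\rho$. Combining this with (7) and $(T+j)^{j/2}\le(j/\eta)^{j/2}e^{\eta T/2}$ gives
$$|G_j(g,z)|\le C\,\Xi\, e^{41\eta T}(C_1j/n)^{j/6}.$$
For $j=0$, let $\rho\to0$ instead. Since $41\eta<1/6$, the lemma follows from (6). $\square$

### 3.3 Proof of Theorem 2.2

The function $G(g,1)$ is a polynomial of degree at most $2n$ in $2r$ real variables. The product Gauss–Hermite rule with $n+1$ nodes in each variable therefore evaluates (4) exactly.

The one-dimensional rule has positive weights, its nodes satisfy $t^2\le2n+3$, and it does not overestimate any even moment (Szegő 1975). Applying it to $\exp\{(1-1/n)t^2\}$ shows that its value on $\exp(t^2)$ is at most $e^5\sqrt n$. So the nodes $g$ and weights $\omega_g$ of the product rule satisfy
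$$\sum_g\omega_ge^{\|g\|^2}\le n^C.\tag{8}$$

Let $m=\lfloor\theta n\rfloor$, where $\theta>0$ is a constant with $2\theta\le\eta^3$ and $2eC_1\theta\le2^{-6}$. Then $b_{j+1}\le b_j/2$ for $j<2m$.

The coefficient of $z^k$ in $\langle f\rangle_{zB}$ depends only on the part of $f$ of degree $2k$. Hence $G-\sum_{j\le2m}G_j$ is divisible by $z^{m+1}$. Cauchy's estimate on $|z|=2$, Lemma 3.1 and (8) give, for $J<2m$ and some constant $C_2$,
$$\Big|\operatorname{cyp}P-\sum_g\omega_g\sum_{j\le J}G_j(g,1)\Big|\le n^{C_2}e^{-n}\big(b_{J+1}+2^{-m}e^{4K\sqrt n}\big).\tag{9}$$

If $n$ is bounded or $\varepsilon<2^{-m/2}$, compute $\operatorname{cyp}P$ exactly by dynamic programming over subsets. This takes $O(n^22^n)$ operations, which is polynomial in $n/\varepsilon$.

Otherwise, take the least $J$ with $n^{C_2}b_{J+1}\le\varepsilon/3$. Then $J<2m$, and (9) is at most $2\varepsilon e^{-n}/3$. By minimality, $2^J\le1/b_J\le3n^{C_2}/\varepsilon$. The number of monomials of degree at most $J$ is therefore
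$$\binom{2n+J}{J}\le(3eC_1)^Jb_J^{-6}\le(n/\varepsilon)^C.$$
Since $\Phi$ is affine in each variable, each required coefficient of $\Phi(\xi+w)$ is obtained from at most $2^J$ determinants. The coefficients of $R$ and the derivatives of (5) are then found by truncated power series arithmetic.

Finally, the singular value decomposition and the quadrature rule can be computed to polynomially many bits in polynomial time. The choices of $r$ and of the good coordinates allow a constant tolerance. The quantities inverted, $\xi_l$ and $I+\mathcal B\Delta$, have bounded inverses, and all other quantities are at most exponential in a polynomial of $n$. Polynomially many bits thus keep the rounding error below $\varepsilon e^{-n}/3$. $\square$

## 4. Applications to Dense Graphs

### 4.1 Regular graphs and digraphs

Let $A$ be the adjacency matrix of a loopless digraph whose in-degrees and out-degrees all equal $d\ge cn$. Then $A/d\in\mathcal P_{1/c}$. For an undirected graph with $n\ge3$, replacing each edge by two opposite arcs doubles the count. By Theorem 2.3, we have

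**Theorem 4.1.** *Fix $c>0$. The number of Hamilton cycles in a regular graph or digraph of degree at least $cn$ can be computed deterministically, with relative error $\varepsilon$, in time polynomial in $n/\varepsilon$.*

In particular, the algorithm detects whether the count is zero. When it is positive, Theorem 2.1 also gives a polynomial-time almost uniform sampler. One draws cycle factors by the method of Jerrum, Sinclair and Vigoda (2004) until a Hamilton cycle appears.

### 4.2 Digraphs of large minimum semidegree

**Theorem 4.2.** *Fix $\gamma>0$. The conclusion of Theorem 4.1 holds for all digraphs whose in-degrees and out-degrees are at least $(1/2+\gamma)n$.*

*Proof.* The matrix $A$ is fully indecomposable, so it has a doubly stochastic scaling $P_{uv}=x_uA_{uv}y_v$ (Sinkhorn and Knopp 1967). Let $x_*$ and $y_*$ be the $\ell$th smallest row and column factors, where $\ell=\lceil(1+\gamma)n/2\rceil$. The submatrix on the $\ell$ smallest factors of each kind has total mass at least $2\ell-n$. Hence $x_*y_*\ge\gamma/n$.

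Every vertex has at least $\gamma n/2$ in-neighbours $u$ with $x_u\ge x_*$. Therefore $y_v\le2/(\gamma nx_*)$ for all $v$, and consequently $x_u\ge\gamma x_*/2$ for all $u$. The symmetric bounds also hold, so $P\in\mathcal P_K$ with $K=4/\gamma^3$.

The exact scaling need not be computed. Maximize $\sum_v\log(\tilde x_v\tilde y_v)$ subject to $\tilde P=(\tilde x_uA_{uv}\tilde y_v)$ having entries at most $K/n$ and line sums at most one. This is a convex program in the logarithms. Normalizing $x_*=1$ shows that they may be restricted to size $O(\log n)$. The ellipsoid method gives rational feasible factors with objective within one of the optimum.

Then $\|\tilde P\|\le1$ and $\operatorname{cyp}\tilde P\ge e^{-1}\operatorname{cyp}P$. Apply Theorems 2.1 and 2.2 as in Section 2.3, and divide by $\prod_v\tilde x_v\tilde y_v$. $\square$

## Appendix

**Proof of Theorem 2.1**

Let $D$ be the digraph of nonzero entries of $P$. Its in-degrees and out-degrees are at least $n/K$. We call a cycle factor of $D$ a *factor*, and identify it with its set of arcs. For a set $F$ of arcs, $w(F)$ is the product of their entries and $P(F)$ is the sum. A random factor $\sigma$ has probability $w(\sigma)/\operatorname{per}P$.

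### A.1 Typical factors

Brégman's (1973) inequality bounds the permanent of a zero-one matrix with positive row sums $r_u$ by $\prod_u(r_u!)^{1/r_u}$. For $r\le n$ we have $(r!)^{1/r}\le(r+2+\log n)/e$.

Let $M$ be a nonnegative matrix of order at most $n$, with entries at most $K/n$ and row sums $m_u$. Write $nM/K$ as the mean of a zero-one matrix with independent entries. Taking expectations gives
$$\operatorname{per}M\le\prod_u\frac{m_u+K(2+\log n)/n}{e}\le n^C\prod_ue^{m_u-2}.$$
Apply this to submatrices of $P$, and to $P$ with the entries in an arc set $Y$ divided by $e$. Using $\operatorname{per}P\ge e^{-n}$ and Markov's inequality, we obtain
$$\operatorname{pr}(F\subseteq\sigma)\le n^Ce^{|F|}w(F),\tag{10}$$
$$\operatorname{pr}\{|\sigma\cap Y|\le P(Y)/4\}\le n^Ce^{-P(Y)/4}.\tag{11}$$

The expected number of cycles of $\sigma$ is $O(\log n)$. For regular digraphs this is due to Christoph et al. (2025), and an entropy argument also covers our case. Give the vertices independent uniform times in $[0,1]$, and reveal $\sigma(v)$ in that order. Let $m_v$ be the mass of row $v$ on the columns still available when $v$ is reached. At most one of these columns closes a cycle; multiply its weight by $e$. The chain rule and Gibbs' inequality give
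$$\log\operatorname{per}P+E(\text{number of cycles})\le\sum_vE\log(m_v+2K/n).$$
Given $\sigma$ and the time $t$ of $v$, the mean of $m_v$ is at most $1-t+K/n$. By Jensen's inequality, the right side is at most $n\int_0^1\log(t+3K/n)\,dt=-n+O(\log n)$, as required.

Call arcs $ab$ and $a'b'$ *partners* if $ab'$ and $a'b$ are also arcs. When two partners lie on different cycles of a factor, replacing them by $ab'$ and $a'b$ merges those cycles. We call this a *switch*.

For $\rho>0$, repeatedly delete an arc with fewer than $\rho n^2$ partners among those remaining, and let $E_\rho$ be what is left. The deleted set $Y$ contains at most $2\rho n^2|Y|$ ordered pairs of partners. By two applications of Cauchy–Schwarz, it contains at least $|Y|^4/n^4$. Hence $|Y|\le(2\rho)^{1/3}n^2$.

Define $\rho_0$ by $K^2(2\rho_0)^{1/3}=(8e)^{-4}$, and call $E_{\rho_0}$ the *core*. For a cycle $Z$, let $x(Z)$ be the least $x\in\{1,2,4,\ldots\}$ such that at least half of its arcs lie in $E_{\rho_0/x}$.

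**Lemma A.1.** *With probability at least $1/2$, the factor $\sigma$ has the following properties, in which case we call it typical.*

1. *It has $O(\log n)$ cycles, and $\prod_Zx(Z)\le n^C$, the product being over these cycles.*
2. *Every path in $\sigma$ with at least $C\log n$ arcs has more than half of them in the core. The squared orders of the components of $\sigma\setminus E_{\rho_0}$ sum to $O(n)$.*
3. *For each $\rho=\rho_02^{-j}\ge n^{-1/2}$ with $j\ge0$, every arc of $E_\rho$ has at least $\rho n/(4K)$ partners in $\sigma\cap E_\rho$.*
4. *Every vertex has at least $n/(8K^3)$ out-neighbours among the heads of the core arcs of $\sigma$, and at least that many in-neighbours among their tails.*

*Proof.* Property 3 follows from (11) and a union bound. So does property 4, since at least $n^2/(2K^2)$ core arcs have their head in a given out-neighbourhood, and likewise for tails.

For $\rho\le\rho_0$, let $B_\rho$ be the part of $P$ supported outside $E_\rho$. The bound on deleted arcs gives
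$$\theta_\rho:=2e\|B_\rho\|_F^{1/2}\le\tfrac14(\rho/\rho_0)^{1/12}.$$
Consider cycles of length $\ell\ge2$ with more than half of their arcs outside $E_\rho$. There are at most $2^\ell$ choices for the positions of these arcs. For each choice, the total weight is at most the trace of a product of copies of $P$ and $B_\rho$. At least two factors equal $B_\rho$, so the trace is at most $\|B_\rho\|_F^{\ell/2}$. The sum of $e^\ell w(Z)$ over these cycles is thus at most $\theta_\rho^\ell$. It follows that
$$\sum_{Z:\,x(Z)>1}e^{|Z|}w(Z)x(Z)^{1/7}\le\sum_{j\ge0}2^{-j/6}2^{(j+1)/7}=O(1).$$
Summing (10) over families of disjoint cycles gives $E\prod_Zx(Z)^{1/7}\le n^C$. By Markov's inequality, property 1 holds with probability at least $3/4$.

Similarly, the sum of $e^\ell w(F)$ over paths $F$ with $\ell$ arcs, at least half outside the core, is at most $n4^{-\ell}$. With (10), this proves the first part of property 2 with probability $1-o(1)$.

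Let $N_\ell$ count the components of $\sigma\setminus E_{\rho_0}$ that are paths with $\ell\ge1$ arcs. By (10), $\operatorname{pr}(N_\ell\ge j)\le n^C(n4^{-\ell})^j/j!$. So with probability $1-o(1)$ we have $N_\ell\le6n4^{-\ell}+\log^2n$ for all $\ell$. Every component has order $O(\log n)$, and $O(\log n)$ of them are cycles. This proves the second part. $\square$

### A.2 Reduction to a bounded number of cycles

**Lemma A.2.** *There is a set of factors of total weight at least $n^{-C}\operatorname{per}P$, each of which has $O(1)$ cycles and differs from a typical factor in $O(\log n)$ arcs.*

*Proof.* Start from a typical $\sigma$. Call a cycle $Z$ of $\sigma$ *exceptional* if $x(Z)>\rho_0\sqrt n$. By property 1 there are $O(1)$ of these.

While there is a nonexceptional cycle of length at most $\rho_0n/(8K)$, take a shortest one, $Z$, of length $\ell$. Choose uniformly a pair consisting of an arc of $Z$ and a partner on another cycle of length greater than $\log^3n$, and switch them. The process stops after $O(\log n)$ steps, at a factor $\tau$ of the required form.

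If $\ell\le\log^3n$, then $Z$ is a cycle of $\sigma$. At least $\ell/2$ of its arcs have $\rho_0n/\{4Kx(Z)\}\ge\sqrt n/(4K)$ or more partners in $\sigma$. Only $O(\log^4n)$ of these partners are unavailable. There are thus at least $\ell n/\{Cx(Z)\}$ possible switches.

If $\ell>\log^3n$, then $Z$ is made up of $O(\log n)$ paths of $\sigma$ and $O(\log n)$ other arcs. By property 2 it contains at least $\ell/3$ core arcs. By property 3, each has at least $\rho_0n/(8K)-o(n)$ available partners. There are thus at least $\ell n/C$ possible switches.

The lengths $\ell_1,\ldots,\ell_j$ selected in a run are nondecreasing. By property 1, a given run from $\sigma$ has probability at most $n^C\prod_i(n\ell_i)^{-1}$. Also $w(\sigma)\le K^{4j}w(\tau)\le n^Cw(\tau)$.

After a switch, the vertices of $Z$ form an interval of $\ell$ vertices on the merged cycle. Given $\ell$, the step can therefore be reversed in at most $n$ ways. For every $\tau$, it follows that
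$$\sum_{\sigma\text{ typical}}w(\sigma)\operatorname{pr}(\sigma\to\tau)\le n^Cw(\tau)\prod_{\ell=2}^n(1-1/\ell)^{-1}=n^{C+1}w(\tau).$$
Sum over the possible outcomes $\tau$ and use Lemma A.1. $\square$

### A.3 Completion to a Hamilton cycle

We first record a partition lemma.

**Lemma A.3.** *Let $0<\delta\le1$, $0<\beta\le\delta^2/2$ and $\gamma=\beta\delta^2/48$. For large $n$, a graph with at most $n$ vertices and minimum degree at least $\delta n$ has a partition into at most $2/\delta$ classes with the following properties.*

- *Every vertex has at least $\beta n$ neighbours in its own class.*
- *For each class $Q$ and each $T\subseteq Q$ with $|T|\ge\beta n$, there is a chain $T=T_0\subseteq\cdots\subseteq T_s=Q$, with $s\le1+1/\gamma$, in which every vertex of $T_{j+1}\setminus T_j$ has at least $\gamma n$ neighbours in $T_j$.*

*Proof.* Among partitions into classes of size at least $\delta n/2$, minimize the number of edges between classes minus $2\gamma n^2$ times the number of classes. At most $4\gamma n^2/\delta$ edges then join different classes.

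A set of size between $\beta n/2$ and $3\delta n/4$ sends at least $\beta\delta n^2/8\ge(4\gamma/\delta+2\gamma)n^2$ edges to its complement. Every class therefore has more than $3\delta n/4$ vertices, so moving one vertex gives another admissible partition. By minimality, each vertex has at least $\delta^2n/2$ neighbours in its own class.

Any division of a class into two sets of size at least $\beta n/2$ cuts at least $2\gamma n^2$ edges. This follows from minimality if both sets have size at least $\delta n/2$, and from the preceding count otherwise. Form $T_{j+1}$ by adding all vertices of $Q$ with at least $\gamma n$ neighbours in $T_j$. Each step adds at least $\gamma n$ vertices until fewer than $\beta n/2$ remain, and the next step adds the rest. $\square$

**Lemma A.4.** *Suppose $D$ has a Hamilton cycle. Then every factor $\tau$ in Lemma A.2 differs from some Hamilton cycle in $O(1)$ arcs.*

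*Proof.* Let $H$ be a Hamilton cycle, and let $\sigma$ be the typical factor close to $\tau$. A *linear forest* is a vertex-disjoint union of directed paths.

*Step 1: labels.* Let $\Gamma$ be the graph whose vertices are the core arcs of $\sigma\cap\tau$, with distinct partners adjacent. Its minimum degree is at least $\delta n$, where $\delta=\rho_0/(5K)$. Apply Lemma A.3 with $\beta=\min\{\delta^2/2,\delta/(20K^3)\}$ to obtain classes $Q_1,\ldots,Q_k$.

Give each vertex $v$ of $D$ two labels $p(v),q(v)\in[k]$. We require that $v$ has at least $\beta n$ out-neighbours among the heads of $Q_{p(v)}$, and at least $\beta n$ in-neighbours among the tails of $Q_{q(v)}$. Such labels exist by property 4. For $ab\in Q_i$ we choose $p(a)=q(b)=i$, which is allowed because $ab$ has at least $\beta n$ partners in $Q_i$.

An arc $ab$ has *type* $(p(a),q(b))$, and is *crossing* if $p(a)\ne q(b)$. In every row and column of $P$, the crossing arcs have mass at most $1-\beta/K$. Let $X_0$ be the set of crossing arcs of $\tau$. By property 2, its components have order $O(\log^2n)$, and their squared orders sum to $O(n)$.

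With $\mathbf e_i$ the unit vectors of $\mathbb Z^k$, put
$$\operatorname{div}X=\sum_{ab\in X}(\mathbf e_{p(a)}-\mathbf e_{q(b)}),\qquad h=\sum_v(\mathbf e_{p(v)}-\mathbf e_{q(v)}).$$
Every factor has divergence $h$, and so does $X_0$. For a vector such as $h$ and a set $A\subseteq[k]$, write $h(A)=\sum_{i\in A}h_i$. Let $Y_A$ be the set of arcs $ab$ with $p(a)\in A$ and $q(b)\notin A$. Since $P$ is doubly stochastic,
$$P(Y_A)=h(A)+P(Y_{A^c})\ge h(A).\tag{12}$$

*Step 2: a bounded connecting system.* Let $H_t$ be the number of arcs of $H$ of crossing type $t$. By the pigeonhole principle, there are bounded numbers $M<M'$ such that no $H_t$ and no $|h(A)|$ lies in $(M,M']$. We may require $M'$ to exceed any prescribed function of $M$ and $K$. Below, $O_M$ allows dependence on $M$ and $K$, but not on $M'$.

Call $t$ *rare* if $H_t\le M$, and *frequent* otherwise. Consider the following conditions on integers $g_t$:

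- $g_t=H_t$ for rare $t$, and $g_t\ge1$ for frequent $t$;
- $\sum_{t=(i,j)}g_t(1_{i\in A}-1_{j\in A})=h(A)$ whenever $|h(A)|\le M$.

They are satisfied by $g_t=H_t$. Only finitely many such systems exist for given $k$ and $M$, so there is a solution with all $g_t=O_M(1)$.

Let $F_0$ be the linear forest formed by the arcs of $H$ of rare types. For each pair $(p(v),q(v))$ occurring outside $V(F_0)$, choose one representative vertex outside $V(F_0)$. For each frequent $t$, choose $g_t$ arcs of $H$ of type $t$. Since $M'$ is large, all these arcs can be taken vertex-disjoint from each other, from $F_0$ and from the representatives.

Let $F$ consist of these arcs and $F_0$, and let $W$ consist of $V(F)$ and the representatives. We regard $(W,F)$ as a system of paths, with the representatives as trivial paths. Then $|W|=O_M(1)$. Since $|F|\le M'$,
$$\operatorname{div}F(A)\ge h(A)\quad\text{unless }h(A)>M'.\tag{13}$$

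Let $\sim$ be the equivalence relation on $[k]$ generated by $q(u)\sim p(v)$ for each path of $(W,F)$ with first vertex $u$ and last vertex $v$. We claim that it has a single class.

The representatives give $q(v)\sim p(v)$ for all $v\notin V(F_0)$. A chosen arc $ab$ of frequent type then gives $p(a)\sim q(a)\sim p(b)\sim q(b)$. Hence $p(a)\sim q(b)$ for every arc $ab$ of $H\setminus F_0$. Following $H$ shows that all labels of vertices outside $V(F_0)$ are equivalent. Every label occurs there, which proves the claim.

*Step 3: restoring the divergence.* We construct a linear forest $X$ of crossing arcs such that
$$\operatorname{div}X=h,\qquad |X\triangle X_0|=O(1),\qquad\text{the arcs of }X\text{ meeting }W\text{ are exactly those of }F.\tag{14}$$

Obtain $X_1$ from $X_0$ by deleting the arcs meeting $W$, deleting one arc from each remaining cycle, and adding $F$. Then $N=|X_1\triangle X_0|=O_M(1)$. The deficit $h'=h-\operatorname{div}X_1$ satisfies $h'(A)\le N$ for all $A$.

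A *move from $i$ to $j$* is a modification of $X_1$ that changes its divergence by $\mathbf e_i-\mathbf e_j$. We build a family of compatible moves in which, for every $A$, at least $h'(A)$ go from $A$ to $A^c$.

Deleting an arc of $(X_1\setminus F)\cap Y_{A^c}$ is a move from $A$ to $A^c$. For every $A$ with at least $h'(A)$ such arcs, reserve $\max\{h'(A),0\}$ of them.

For any other $A$, let $L=(X_1\setminus F)\cap Y_A$ and $m=|L|$. The definition of $h'$ gives $m<h(A)-\operatorname{div}F(A)$. By (13),
$$h(A)>M',\qquad m\le h(A)+|F|.\tag{15}$$
For each such $A$ we construct $N$ moves, one at a time and each of bounded size.

At a given stage, let $V_0$ contain $W$, the vertices of the reserved arcs and of earlier moves, and all their neighbours in $X_1$. Let $U$ be the undirected graph on $[n]$ formed by $X_1$ and the arcs added by earlier moves. It will remain a forest. Its components have order $O_M(\log^2n)$, and their squared orders sum to $O_M(n)$.

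Let $Y$ consist of the arcs of $Y_A$ that avoid $V_0$ and join different components of $U$. Since $|V_0|=O_M(1)$ and each entry of $P$ is at most $K/n$, (12) gives
$$P(Y)\ge h(A)-O_M(1).\tag{16}$$

Call a vertex a *free tail* if it is not the tail of an arc of $L$, and define *free heads* likewise. Put $s_0=\lceil2K/\beta\rceil$. We claim that for some $s\le s_0$ there are arcs
$$a_0b_1,\ a_1b_2,\ \ldots,\ a_sb_{s+1}\in Y,\qquad a_1b_1,\ \ldots,\ a_sb_s\in L,$$
where $a_0$ is a free tail, $b_{s+1}$ is a free head, and $a_0,\ a_1b_1,\ \ldots,\ a_sb_s,\ b_{s+1}$ lie in distinct components of $U$.

We use a layering in the manner of Hopcroft and Karp (1973). Let $S_0=\emptyset$. Let $S_{j+1}$ contain each $ab\in L$ for which $a$ has at least $\sqrt n$ out-neighbours in $Y$ that are free heads or heads of arcs in $S_j$. These sets are increasing.

If $Y$ has an arc from a free tail to a free head, take $s=0$. Suppose instead that the head of some arc of $S_{s_0}$ receives at least $\sqrt n$ arcs of $Y$ from free tails. Take that arc as $a_1b_1$, descend through the layers to a free head, and then choose $a_0$. Each choice has at least $\sqrt n$ options, so the components already used can be avoided.

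If neither case occurs, choose $j<s_0$ with $|S_{j+1}\setminus S_j|\le m/s_0$. Consider the rows indexed by tails of $S_{j+1}$ and the columns indexed by heads of $L\setminus S_j$. There are at most $m(1+1/s_0)$ of them.

An arc of $Y$ outside these rows and columns ends at a free head or a head of $S_j$. It either starts at a tail of $L\setminus S_{j+1}$, or joins a free tail to a head of $S_j$. There are at most $2m\sqrt n$ such arcs. Hence
$$P(Y)\le m(1+1/s_0)(1-\beta/K)+2Km/\sqrt n\le m\{1-\beta/(3K)\}.$$
For large $M'$ this contradicts (15) and (16), and the claim follows.

The move adds the arcs $a_jb_{j+1}$ and deletes the arcs $a_jb_j$. It also deletes the arc of $X_1$ leaving $a_0$ and the arc of $X_1$ entering $b_{s+1}$, if they exist. Neither of these two arcs belongs to $Y_A$. The change in divergence is therefore $\mathbf e_i-\mathbf e_j$ for some $i\in A$ and $j\notin A$. The added arcs join distinct components in a chain, so $U$ remains a forest.

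Now regard all the moves as arcs of capacity one on $[k]$. By the integral max-flow min-cut theorem, some subfamily changes the divergence by exactly $h'$. Perform these moves to obtain $X$. Each constructed move is vertex-disjoint from $W$ and from all other moves, so in-degrees and out-degrees remain at most one. There is no cycle, because $U$ is a forest. This proves (14).

*Step 4: joining the paths.* Add to $X$ all noncrossing arcs of $\tau$ that meet neither $W$ nor an arc of $X\setminus X_0$. The result has $O(1)$ cycles. Each contains a noncrossing arc, and we delete one from each.

We obtain a spanning linear forest $G$ with $|G\triangle\tau|=O(1)$, whose maximal paths include those of $(W,F)$. Since $\operatorname{div}G=h$, the last vertices $a$ of the paths can be paired with the first vertices $b$ so that $p(a)=q(b)$ in every pair.

For an arc $f\in Q_i$, consider the two *stretches* of $\lceil\log^2n\rceil$ arcs immediately before and after it on $\tau$. Call $f$ *usable* if its cycle has length greater than $3\log^2n$ and each stretch contains at least $\log n$ arcs of $Q_i$. All but $o(n)$ arcs of $Q_i$ are usable. Indeed, divide the long cycles into intervals of length at most $\log^2n$, using $O(n/\log^2n)$ intervals. Each contains $O(\log n)$ unusable arcs of $Q_i$.

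For each pair $(a,b)$, with common label $i$, choose a path $f_1,\ldots,f_s$ of bounded length in $\Gamma[Q_i]$. We require that $a$ has an arc to the head of $f_1$, and that the tail of $f_s$ has an arc to $b$. Lemma A.3, applied to the set $T$ of possible last terms, gives at least $\gamma n$ choices at every step. So all the $f_j$, over all pairs, can be chosen usable, with vertex-disjoint stretches, and so that they and their stretches lie in $G$.

Delete the $f_j$. Add the arcs from $a$ to the head of $f_1$, from the tail of each $f_j$ to the head of $f_{j+1}$, and from the tail of $f_s$ to $b$. This gives a factor $\tau'$ that differs from $\tau$ in $O(1)$ arcs, and hence has $O(1)$ cycles.

*Step 5: merging.* Starting from $\tau'$, switch two surviving arcs of $V(\Gamma)$ whenever they are partners on different cycles. This stops after $O(1)$ switches. By Lemma A.3, the graph $\Gamma[Q_i]$ stays connected when $O(1)$ vertices are removed. All surviving arcs of $Q_i$ therefore lie on one cycle $Z_i$.

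Switches only merge cycles, and every chosen stretch retains an arc of its class. Thus both ends of every arc added for a pair with label $i$ lie on $Z_i$. Every cycle of $\tau'$ contains such an added arc, so the $Z_i$ cover all vertices.

A path of $(W,F)$ from $u$ to $v$ is contained in $\tau'$, and hence $Z_{q(u)}=Z_{p(v)}$. By Step 2 all the $Z_i$ coincide, and the final factor is a Hamilton cycle. $\square$

To finish, suppose $\operatorname{cyp}P>0$. Assign to each factor in Lemma A.2 a Hamilton cycle given by Lemma A.4. Their weights differ by a bounded factor, and each Hamilton cycle is assigned at most $n^{C}$ times. Therefore $\operatorname{cyp}P\ge n^{-C}\operatorname{per}P$ for large $n$. Increasing $C$ covers the remaining $n\ge2$. $\square$
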